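# Spectral gaps in all degrees for weakly Kähler hyperbolic manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bei, Diverio, Eyssidieux and Trapani proved a spectral gap for $(p,0)$-forms on the universal cover of a suitable modification of a weakly Kähler hyperbolic manifold. We remove both the modification and the nefness hypothesis. For nef classes we obtain a gap in every degree outside a band around the middle one. The width of the band is a numerical defect of semismallness, and it is optimal for every morphism from a projective manifold to a Kähler hyperbolic manifold. We also prove Eyssidieux's vanishing conjecture for the $L^2$ intersection cohomology of subvarieties of Kähler hyperbolic manifolds. Finally, we show that weakly Kähler hyperbolic manifolds of any dimension are Kobayashi hyperbolic modulo a proper subvariety.

## 1. Introduction

Let $X$ be a compact connected Kähler manifold of dimension $m\ge1$. Let $\pi:\tilde X\to X$ be a $\Gamma$-covering, that is, a possibly disconnected principal bundle with countable discrete group $\Gamma$. A class $\alpha=[a]\in H^{1,1}(X,\mathbb R)$ is *hyperbolic* if $\pi^*a=d\theta$ for a bounded smooth real 1-form $\theta$. Pull-backs of hyperbolic classes are hyperbolic for the pulled-back covering.

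Taking the universal covering, $X$ is *Kähler hyperbolic* if it has a hyperbolic Kähler class, and *weakly Kähler hyperbolic* if it has a hyperbolic nef and big class.

We write $\Delta_{p,q}$ for the $\bar\partial$-Laplacian on $L^2$ forms of type $(p,q)$ on $\tilde X$, for the lift of an arbitrary Kähler metric on $X$. Its spectrum $\sigma(\Delta_{p,q})$ is unchanged when $(p,q)$ is replaced by $(q,p)$ or $(m-p,m-q)$.

### Previous results

Gromov [Gro] proved that a Kähler hyperbolic manifold is projective, that $0\notin\sigma(\Delta_{p,q})$ for $p+q\ne m$, and that $h^{p,m-p}_{(2)}>0$. The constants in this gap were recently sharpened in [CCL].

For weakly Kähler hyperbolic $X$, Theorem A of [BDET] gives a modification of $X$ on whose universal cover $0\notin\sigma(\Delta_{p,0})$ for $p<m$ and $\ker\Delta_{m,0}\neq0$. Hence $X$ is projective and of general type. The authors ask whether the modification can be avoided [BDET, §3.1]. They note that it can be when the class has a semipositive representative that is positive almost everywhere. They treat all bidegrees for surfaces only. Their Theorem C confines entire curves to a proper subvariety $Z_X$, and they prove hyperbolicity modulo $Z_X$ for surfaces.

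Later work established the birational invariance of weak Kähler hyperbolicity [BCDT] and gap theorems for positive vector bundles [BDT]. Theorem B of [BDET], on general type, has been extended to Brody hyperbolic manifolds in recent preprints [OAI, QT], which we do not use.

Related $L^2$ vanishing theorems concern holomorphic forms for generically large linear fundamental groups [DW], and semismall Albanese maps [DL]. Eyssidieux conjectured that the $L^2$ intersection cohomology of a subvariety of a Kähler hyperbolic manifold vanishes outside the middle degree [Eys, §1.4].

### New results

For a big class $\alpha$, let $B\subsetneq X$ be its non-Kähler locus. Put $c=m-\dim B\ge1$, with $\dim\emptyset=-1$.

**Theorem 1.** *Let $\alpha$ be big and hyperbolic, not necessarily nef.*

*(a) If $p+q<m$ and $\min(p,q)<c$, then $0\notin\sigma(\Delta_{p,q})$.*

*(b) Zero is an isolated eigenvalue of $\Delta_{m,0}$, we have $\chi(X,K_X)=h^{m,0}_{(2)}>0$, and $X$ is of general type.*

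*(c) If $\tilde X$ is the universal covering and $\alpha^m\neq0$ (for instance if $\alpha$ is nef), then $(-1)^{m-p}\chi(X,\Omega^p_X)=h^{p,m-p}_{(2)}>0$ for $0\le p<c$.*

This contains Theorem A of [BDET] and answers the question above. I do not know a manifold with a big hyperbolic class that is not weakly Kähler hyperbolic.

For a nef class $\alpha$ and an irreducible subvariety $Z\subseteq X$, let $\operatorname{nd}(\alpha|_Z)$ be the largest $\nu$ with $\alpha^\nu\omega^{\dim Z-\nu}\cdot Z>0$, where $\omega$ is a Kähler class. Define
$$\delta(\alpha)=\max_Z\big(2\dim Z-\operatorname{nd}(\alpha|_Z)\big)-m\ \ge 0 .$$

**Theorem 2.** *Let $X$ be projective and let $\alpha$ be nef and hyperbolic. If $0\in\sigma(\Delta_{p,q})$, there is an irreducible subvariety $Z\subseteq X$ with*
$$\max(p,q)\le\dim Z,\qquad p+q\le 2\dim Z-\operatorname{nd}(\alpha|_Z).$$
*In particular, $0\notin\sigma(\Delta_{p,q})$ whenever $|p+q-m|>\delta(\alpha)$.*

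*If $\delta(\alpha)=0$ and $\tilde X$ is the universal covering, then also $(-1)^{m-p}\chi(X,\Omega_X^p)=h^{p,m-p}_{(2)}>0$ for all $0\le p\le m$, and $(-1)^m\chi_{\rm top}(X)>0$.*

The class need not be big, rational or semipositive. The theorem applies to every weakly Kähler hyperbolic manifold. For example, such a threefold satisfies Gromov's vanishing and nonvanishing theorems in full, provided $\alpha$ is not numerically trivial on any surface.

If $\alpha$ is the pull-back of a Kähler class by a morphism $f$, then $\operatorname{nd}(\alpha|_Z)=\dim f(Z)$. So $\delta(\alpha)$ is the usual defect of semismallness $\delta(f)$ [dCM]. In this case we can say more.

For a constructible complex $F$ on a variety $S$ with a $\Gamma$-covering $\tilde S$, put $\mathbb H^j_{(2)}(\tilde S,F)=\mathbb H^j(S,F\otimes\ell^2\Gamma)$, where $\ell^2\Gamma$ is viewed as a local system [Eys]. This is *unreduced* cohomology.

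**Theorem 3.** *Let $S$ be an irreducible subvariety of a Kähler hyperbolic manifold $N$. Let $\tilde S$ be the universal covering of $S$, or the restriction to $S$ of that of $N$. Let $P$ be a perverse sheaf on $S$ which, up to shift, is a direct summand of $Rf_*\mathbb C_Y$ for a morphism $f:Y\to S$ from a projective manifold. Then*
$$\mathbb H^j_{(2)}(\tilde S,P)=0\quad\text{for }j\ne0 .$$
*Moreover, $IH^k_{(2)}(\tilde S)\neq0$ if and only if $k=\dim S$.*

This proves Eyssidieux's conjecture. It also shows that the band in Theorem 2 is optimal.

**Corollary 4.** *Let $f:X\to N$ be a morphism from a projective manifold to a Kähler hyperbolic manifold, and let $\tilde X$ be the pull-back of the universal covering of $N$. Then*
$$b^{(2)}_{m+i}(\tilde X)=\chi\big(N,{}^p\mathcal H^i(Rf_*\mathbb C_X[m])\big)\quad\text{for all } i,$$
*and this number is positive for $i=\pm\delta(f)$. In particular, the $L^2$-Betti numbers vanish outside degree $m$ if and only if $f$ is semismall.*

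Finally, we strengthen Theorem C of [BDET].

**Theorem 5.** *If $\alpha$ is big and hyperbolic, there are $C,\lambda>0$ such that the Kobayashi–Royden metric satisfies*
$$F_X(x,\xi)\ge C^{-1}\operatorname{dist}(x,B)^\lambda\,|\xi|,$$
*with $\operatorname{dist}(x,\emptyset)=1$. Hence $X$ is Kobayashi hyperbolic modulo $B$. In particular, a weakly Kähler hyperbolic manifold is Kobayashi hyperbolic modulo $Z_X$.*

### Method

We use no Monge–Ampère estimates. A standard ultrapower construction turns the absence of a gap into a nonzero cohomology class with Hilbert coefficients, and hyperbolic classes act as zero on such cohomology. We then study how Hodge norms vary with the Kähler class (Lemmas 8 and 11). The use of Hodge–Riemann relations on exceptional loci is in the spirit of de Cataldo and Migliorini [dCM].

We use three standard facts about big classes [Bou, Theorem 3.17], [DP, Theorem 0.5 and §3].

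**(B1)** Let $\alpha=[a]$ be big and let $\omega$ be a Kähler form. After multiplying $\alpha$ by a positive constant, there is $\varphi\le0$ with $a+i\partial\bar\partial\varphi\ge\omega$, smooth outside $B$ and with analytic singularities exactly along $B$.

**(B2)** There is a composition of smooth blow-ups $\mu:X'\to X$ with $\mu^*\alpha=[\omega']+\sum a_i[D_i]$. Here $\omega'$ is Kähler, $a_i\ge0$, and the $D_i$ are smooth hypersurfaces with $\mu(D_i)\subseteq B$.

**(B3)** A nef class with positive top self-intersection is big.

## 2. Hodge theory with Hilbert coefficients

Let $(Y,\omega)$ be a compact Kähler manifold of dimension $n$, and let $E$ be a flat unitary bundle of Hilbert spaces on $Y$. Let $\bar H^k(Y)=\bar H^k(Y,E)$ be the space of smooth closed $E$-valued $k$-forms modulo the $C^\infty$-closure of the exact ones. It is a module over $H^*(Y,\mathbb C)$ and is functorial under pull-back. We omit pull-backs of $E$ from the notation.

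The wedge product and the inner product of $E$ give a sesquilinear scalar-valued product $\{u,w\}$ of forms. We put $(u,w)_Y=\int_Y\{u,w\}$. This pairing descends to $\bar H^*(Y)$.

In a local flat unitary trivialization, the operators of Kähler geometry are the scalar ones tensored with the identity, so the Kähler identities hold. Interior elliptic estimates hold by expanding in an orthonormal basis and summing squares. Sobolev embeddings hold by testing against unit vectors. Thus the Hodge Laplacian $\Delta$ is essentially self-adjoint, and the graph norms of its powers define the $C^\infty$ topology.

Let $\Pi$ be the orthogonal projection onto $\ker\Delta$. For a smooth closed form $u$, the spectral theorem gives
$$u-\Pi u=\lim_{\varepsilon\to0}dd^*(\Delta+\varepsilon)^{-1}u\quad\text{in }C^\infty .$$
Hence $\bar H^k(Y)$ is the Hilbert space of harmonic $k$-forms. Its norm $\|u\|_\omega$ is the least $L^2$ norm of a representative. The usual pointwise linear algebra, applied to harmonic forms, gives the following properties.

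**(H1)** $\bar H^k=\bigoplus_{p+q=k}\bar H^{p,q}$, where $\bar H^{p,q}$ consists of the classes of closed $(p,q)$-forms. Holomorphic pull-back preserves types.

**(H2)** The pairing is nondegenerate, and $|(u,w)_Y|\le\|u\|_\omega\|w\|_\omega$. Pull-back by a modification preserves the pairing, so it is injective. For a smooth hypersurface $D$,
$$([D]u,w)_Y=(u|_D,w|_D)_D,$$
because $\{u,w\}$ is a closed scalar form. In particular, $u|_D=0$ implies $[D]u=0$.

**(H3)** The map $\omega^r:\bar H^{n-r}\to\bar H^{n+r}$ is an isomorphism. Let $v\in\bar H^{a,b}$, with $a+b=n-r$, be *primitive*, meaning $\omega^{r+1}v=0$. Then
$$\epsilon\,(\omega^rv,v)_Y=r!\,\|v\|^2_\omega=\tfrac1{r!}\|\omega^rv\|_\omega^2,\qquad \epsilon=i^{a-b}(-1)^{(a+b)(a+b-1)/2}.$$
The constant $\epsilon$ does not depend on $n$.

**(H4)** The Hodge and Lefschetz decompositions are orthogonal, and $\|\omega^iv\|_\omega$ is a universal multiple of $\|v\|_\omega$ for primitive $v$. By (H3), two Kähler classes that act in the same way on $\bar H^*(Y)$ therefore define the same norm.

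Now let $\pi:\tilde Y\to Y$ be a $\Gamma$-covering, and fix a nonprincipal ultrafilter on $\mathbb N$. The *ultrapower* of a Hilbert space is the space of bounded sequences modulo those tending to zero along the ultrafilter, with the limit inner product.

Let $E_0$ be the flat bundle with fibres $\ell^2(\pi^{-1}y)$. Its $L^2$ forms are the $L^2$ forms on $\tilde Y$. **From now on, $E$ is the fibrewise ultrapower of $E_0$.**

**Lemma 6.** *If $0\in\sigma(\Delta_{p,q})$ on $\tilde Y$, then $\bar H^{p,q}(Y,E)\ne0$.*

*Proof.* Choose unit vectors $u_k$ in the spectral subspaces for $[0,1/k]$, and view them as $E_0$-valued forms on $Y$. By the elliptic estimates, they are bounded in every $C^l$ norm, and $\Delta u_k\to0$ uniformly.

Let $u(y)$ be the class of the sequence $(u_k(y))$. Taylor's formula with uniform remainders shows that $u$ is smooth and that its derivatives are the classes of the sequences of derivatives. So $\Delta u=0$. By equicontinuity, $|u_k|^2\to|u|^2$ uniformly along the ultrafilter. Hence $\|u\|_{L^2}=1$. ∎

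**Lemma 7.** *A hyperbolic class $[a]$ acts as zero on $\bar H^*(Y,E)$.*

*Proof.* We first replace the bounded primitive $\theta$ by one whose derivatives are all bounded. Cover $Y$ by finitely many coordinate balls $U_i$, each relatively compact in a larger ball on which $a=d\beta_i$. On $\pi^{-1}U_i$ write $\theta-\pi^*\beta_i=dg_i$, with $g_i$ vanishing at the centre of each sheet. Then $g_i$ is bounded.

On overlaps, $g_k-g_i$ is bounded and has differential $\pi^*(\beta_i-\beta_k)$, so all its derivatives are bounded. Let $(\chi_i)$ be the lift of a partition of unity subordinate to $(U_i)$. The primitive $\theta'=\theta-d\sum\chi_ig_i$ equals $\pi^*\beta_k+d\sum_i\chi_i(g_k-g_i)$ over $U_k$. Hence it has bounded derivatives of all orders.

Multiplication by $\theta'$, sheet by sheet, defines an $\operatorname{End}(E_0)$-valued 1-form $\Theta$ on $Y$. It is smooth in operator norm and satisfies $d\Theta=a\cdot\mathrm{Id}$. It induces a form with the same properties on $E$. For closed $u$ we get $a\wedge u=d(\Theta\wedge u)$. ∎

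## 3. Proof of Theorem 1

### Part (a)

By symmetry and Lemma 6, it suffices to show that $\bar H^{p,q}(X)=0$ when $p+q=m+r$ with $r\ge1$ and $\max(p,q)>\dim B$.

Take $\mu:X'\to X$ as in (B2), and let $u$ be the pull-back to $X'$ of a class in $\bar H^{p,q}(X)$. The map $\mu|_{D_i}$ has rank at most $\dim B$, so it annihilates $(p,q)$-forms. Thus $u|_{D_i}=0$ and $[D_i]u=0$. Since $\mu^*\alpha$ acts as zero, $\omega'u=0$.

Write $u=\omega'^rv$ by (H3). Then $v$ is primitive on $X'$. Its restriction to $D_i$ has degree $(m-1)-(r-1)$ and satisfies $\omega'^rv|_{D_i}=u|_{D_i}=0$. So it is primitive on $D_i$. By (H2) and (H3),
$$0=\epsilon\,(\mu^*\alpha\cdot\omega'^{r-1}v,v)_{X'}=r!\,\|v\|^2_{\omega'}+(r-1)!\sum_i a_i\|v|_{D_i}\|^2_{\omega'}.$$
Hence $v=0$ and $u=0$. Since $\mu^*$ is injective, (a) follows.

Fix $0\le p<c$. By (a) and symmetry, $\Delta_{p,q}$ is invertible for all $q\neq m-p$. The operator $\bar\partial+\bar\partial^*$ maps the spectral subspace of $\Delta_{p,m-p}$ for $(0,\varepsilon)$ injectively into the sum of those of $\Delta_{p,m-p\pm1}$. Therefore
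$$\sigma(\Delta_{p,m-p})\cap(0,\varepsilon)=\emptyset\quad\text{for small }\varepsilon>0. \tag{1}$$

### Part (c)

Gromov's Vafa–Witten argument gives the following ([Gro, §2], [BDET, §3.2]; see also [BDT]). If a class $\alpha$ with $\alpha^m\ne0$ is hyperbolic for the universal covering, then $0\in\sigma(\bigoplus_q\Delta_{p,q})$ for each $p$.

For $p<c$, part (a) and (1) then give $\ker\Delta_{p,m-p}\ne0$. Atiyah's formula $\chi(X,\Omega^p_X)=\sum_q(-1)^qh^{p,q}_{(2)}$ [Ati] proves (c).

### Part (b)

A big class can have $\alpha^m=0$, so we replace the index argument by a construction of sections. It uses ideas of Napier–Ramachandran [NR] and Takayama [Tak]. We work on one component of $\tilde X$, take $\varphi$ as in (B1), and put $\tilde B=\pi^{-1}B$.

There is no compact irreducible subvariety $W\not\subseteq\tilde B$ of dimension $l>0$ in $\tilde X$. Otherwise, pulling (B1) back to a resolution of $W$ and using $\pi^*a=d\theta$ would give
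$$0=\int_W\pi^*a\wedge\omega^{l-1}\ge\int_W\omega^l>0 .$$

For $s>0$, let $L_s$ be the trivial Hermitian line bundle on $\tilde X$ with connection $d-is\theta$. It is holomorphic with curvature form $s\pi^*a$. We need the following interpolation property.

$(*)$ Let $\Sigma\subset\tilde X\setminus\tilde B$ be finite. Let $G$ be quasi-plurisubharmonic and bounded above, with $i\partial\bar\partial G\ge-\frac s2\omega$. Suppose that in coordinates centred at each point of $\Sigma$ we have $G\le m\log|z|^2+O(1)$, with $G$ locally bounded on a punctured neighbourhood. Then $L^2$ holomorphic sections of $K_{\tilde X}\otimes L_s$ take arbitrary values on $\Sigma$.

Indeed, the weight $e^{-s\varphi-G}$ gives $L_s$ curvature at least $\frac s2\omega$. Since $\tilde X$ is complete Kähler, every $\bar\partial$-closed $L_s$-valued $(m,1)$-form of finite weighted norm has a primitive of finite weighted norm [Dem, Théorème 5.1]. Use this to correct a sum of cut-off local holomorphic sections. The poles of $G$ force the correction to vanish on $\Sigma$. The weight is bounded below by a positive constant, so the resulting section is $L^2$ without the weight.

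For one fixed large $s_0$, property $(*)$ applies to every finite $\Sigma\subset\tilde X\setminus\tilde B$ with mutual distances at least 1. One takes for $G$ a sum of cut-off logarithms in disjoint coordinate balls of uniform size.

Let $\mathcal W$ be the space of $L^2$ holomorphic sections of $K_{\tilde X}\otimes L_{s_0}$. This bundle has bounded curvature. Hence $i\partial\bar\partial\log\sum|\sigma_i|^2\ge-C\omega$ for any finitely many nonzero $\sigma_i\in\mathcal W$, with $C$ independent of the sections. By the sub-mean value inequality, each $\sigma\in\mathcal W$ is bounded.

Fix $x\notin\tilde B$. Let $\mathcal W_k\subset\mathcal W$ consist of the sections vanishing to order at least $k$ at $x$. It has finite codimension.

We claim that $x$ is isolated in the common zero set of $\mathcal W_k$. Otherwise this set contains a closed irreducible subvariety $W\ni x$ of positive dimension, which must be noncompact. The dense subset $W\setminus\tilde B$ then contains arbitrarily large finite sets $\Sigma$ with mutual distances at least 1. Evaluation on $\Sigma$ is surjective on $\mathcal W$ and zero on $\mathcal W_k$. This contradicts finite codimension.

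Given $s>0$, take $k\ge2mC/s$. Choose finitely many $\sigma_i\in\mathcal W_k$ having $x$ as an isolated common zero. Apply $(*)$ with $\Sigma=\{x\}$ and $G=\frac mk\log\sum|\sigma_i|^2$. We obtain a nonzero $L^2$ form $u$ of type $(m,0)$ with $\bar\partial u=is\,\theta^{0,1}\wedge u$. Thus
$$\|\bar\partial u\|\le s\|\theta\|_\infty\|u\|.$$
By completeness, $u$ lies in the form domain of $\Delta_{m,0}$. Since $s$ is arbitrary, $0\in\sigma(\Delta_{m,0})$.

By (1) with $p=0$ and conjugation, zero is an isolated eigenvalue. Atiyah's formula gives $\chi(X,K_X)=h^{m,0}_{(2)}>0$.

Finally, $\alpha$ is also hyperbolic for the universal covering. That covering therefore has a nonzero $L^2$ holomorphic $m$-form, and no compact positive-dimensional subvariety through a general point. These two properties imply that $X$ is of general type, by [Kol, Corollary 13.10], as in [BDET, Theorem 4.1]. ∎

## 4. Proof of Theorem 2

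The next lemma shows that adding a divisor to the Kähler class cannot increase the norm of a class vanishing on that divisor.

**Lemma 8.** *Let $Y$ have dimension $n$, and let $u\in\bar H^{p,q}(Y)$ with $p+q=n+r$ and $r\ge1$. Let $\omega_0,\omega_1$ be Kähler forms with $\omega_0u=\omega_1u=0$. Suppose that $\omega_1-\omega_0$ acts on $\bar H^*(Y)$ as $D=\sum a_i[D_i]$, where $a_i\ge0$ and the $D_i$ are smooth hypersurfaces with $u|_{D_i}=0$. Then*
$$\|u\|_{\omega_1}\le\|u\|_{\omega_0}.$$

*Proof.* Put $\omega_t=(1-t)\omega_0+t\omega_1$. The operators $\omega_t^r:\bar H^{p-r,q-r}\to\bar H^{p,q}$ are bounded, invertible and polynomial in $t$. So the solution $v_t$ of $\omega_t^rv_t=u$ is smooth in $t$, and
$$\omega_t^r\dot v_t=-rD\,\omega_t^{r-1}v_t .$$
Since $\omega_tu=0$, the class $v_t$ is $\omega_t$-primitive on $Y$. Since $u|_{D_i}=0$, its restriction is $\omega_t$-primitive on $D_i$. By (H3), $\|u\|^2_{\omega_t}/r!=\epsilon\,(u,v_t)_Y$. The derivative of this quantity is
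$$\epsilon\,(\omega_t^rv_t,\dot v_t)_Y=\epsilon\,(v_t,\omega_t^r\dot v_t)_Y=-r\sum_ia_i\,\epsilon\,(\omega_t^{r-1}v_t,v_t)_{D_i}.$$
It is nonpositive by (H3) on each $D_i$. ∎

**Proposition 9.** *Let $Y$ be projective of dimension $n$, and let $\alpha$ be a nef hyperbolic class of numerical dimension $\nu$. Let $0\ne u\in\bar H^{p,q}(Y)$. Suppose that $u$ pulls back to zero under every morphism from a projective manifold of dimension less than $n$. Then $p+q\le2n-\nu$.*

*Proof.* Suppose that $j:=2n-p-q<\nu$. Then $\nu\ge1$ and $p+q>n$. The hypotheses persist on projective modifications of $Y$.

On any such model, every divisor class annihilates $u$. This follows from (H2), because a divisor class is a difference of classes of smooth very ample divisors.

Put $e=n-\nu$. Take $e+1$ general sections of a very ample line bundle $A_0$, and blow up their base locus to get a morphism to $\mathbb P^e$. Let $h$ be the pull-back of the Fubini–Study form, with $h=0$ if $e=0$. Then $h\ge0$, $h^{e+1}=0$, and
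$$(\alpha+[h])^n\ge\alpha^\nu[h]^e=\alpha^\nu A_0^e>0 .$$
So $\alpha+[h]$ is big by (B3). By (B2), after further blow-ups,
$$\alpha+[h]=[\omega_0]+\sum a_i[D_i],$$
with $\omega_0$ Kähler, $a_i\ge0$ and $D_i$ smooth. We keep the name $Y$ for this model. The classes $\alpha$, $[h]$ and $[D_i]$ all annihilate $u$, so $\omega_0u=0$.

Choose a smooth very ample divisor $A$ on $Y$ and a Kähler form $\omega_A\in[A]$. The Kähler form $\Omega_\varepsilon=h+\varepsilon\omega_A$ also annihilates $u$. By Lemma 7, $\Omega_\varepsilon-\omega_0$ acts as $\sum a_i[D_i]+\varepsilon[A]$. Lemma 8 gives
$$\|u\|_{\Omega_\varepsilon}\le\|u\|_{\omega_0}\quad\text{for all }\varepsilon>0. \tag{2}$$

Let $w$ be any smooth closed $E$-valued $j$-form. Since $\Omega_\varepsilon\ge\varepsilon\omega_A$, we have $|w|^2_{\Omega_\varepsilon}\le C\varepsilon^{-j}$ pointwise. Since $h^{e+1}=0$, we have $\int_Y\Omega_\varepsilon^n=O(\varepsilon^{\nu})$. By (H2) and (2),
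$$|(u,w)_Y|^2\le C'\|u\|^2_{\omega_0}\,\varepsilon^{\nu-j}\longrightarrow0\quad(\varepsilon\to0).$$
Nondegeneracy of the pairing gives $u=0$, a contradiction. ∎

*Proof of Theorem 2.* By Lemma 6 there is $0\ne u\in\bar H^{p,q}(X)$. Among morphisms $f:Y\to X$ from connected projective manifolds with $f^*u\ne0$, choose one with $n=\dim Y$ minimal. Put $Z=f(Y)$.

After a modification of $Y$, the map $f$ factors through a resolution of $Z$. By (H2), $u$ has nonzero pull-back to that resolution. Minimality gives $\dim Z=n$. Since $f^*u\ne0$, we have $\max(p,q)\le n$.

As $f$ is generically finite onto $Z$, the projection formula gives $\operatorname{nd}(f^*\alpha)\ge\operatorname{nd}(\alpha|_Z)$. By minimality, Proposition 9 applies to $f^*u$, and it gives $p+q\le2n-\operatorname{nd}(\alpha|_Z)$.

This proves the first assertion and the gap for $p+q>m+\delta(\alpha)$. The gap for $p+q<m-\delta(\alpha)$ follows by symmetry.

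If $\delta(\alpha)=0$, then taking $Z=X$ shows that $\alpha^m>0$, and (1) holds for every $p$. The proof of Theorem 1(c) therefore applies to every $p$. Finally, $\chi_{\rm top}(X)=\sum_p(-1)^p\chi(X,\Omega^p_X)$. ∎

## 5. Proofs of Theorem 3 and Corollary 4

Embed $N$ in a projective space. Scale its hyperbolic Kähler form $\kappa$ so that $\kappa\ge\omega_{FS}$. For either choice of $\tilde S$, the map $\tilde S\to N$ lifts to the universal covering of $N$. So $f^*\kappa$ is hyperbolic for $f^*\tilde S$ whenever $f:Y\to S$ is a morphism from a projective manifold.

### Finite models

We use the following standard description (compare [Eys, §1]). For a bounded constructible complex $F$ on $S$, put $M(F)=R\Gamma_c(\tilde S,\pi^{-1}F)$. A triangulation adapted to $F$ shows that $M(F)$ is represented by a bounded complex of finitely generated free $\mathbb C\Gamma$-modules. For any representation $V$ of $\Gamma$, viewed also as a local system, the projection formula gives
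$$R\Gamma(S,F\otimes V)\simeq M(F)\otimes_{\mathbb C\Gamma}V .$$

If $V$ is unitary, the right side is a complex of Hilbert spaces with bounded differentials. Call a cohomology class *negligible* if it is represented by a limit of coboundaries.

Free models are unique up to homotopy equivalence, and morphisms between them are represented by matrices over $\mathbb C\Gamma$. Hence negligibility is independent of the model and is preserved by morphisms $F\to F'$ in the derived category.

For $F=Rf_*\mathbb C_Y$ we may use the simplicial cochain complex of a smooth triangulation of $Y$. Integration over simplices is continuous and induces the de Rham isomorphism. So a class that vanishes in $\bar H^*(Y,V)$ is negligible.

**Lemma 10.** *Let $P$ be a perverse sheaf on $S$, let $H$ be a hyperplane, and let $V$ be unitary. Let $x\in\mathbb H^j(S,P\otimes V)$.*

*(i) If $j>0$, then $x$ restricts to zero on $S\setminus H$.*

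*(ii) If $j<0$ and $x|_{S\cap H}$ is negligible, then $x$ is negligible.*

*Proof.* Put $U=S\setminus H$, a closed subvariety of an affine space. Artin vanishing holds for weakly constructible perverse sheaves on Stein manifolds [KS, Theorem 10.3.8], so it allows local systems of infinite rank. For every representation $V$ it gives
$$\mathbb H^j(U,P\otimes V)=0\quad(j>0),\qquad \mathbb H^j_c(U,P\otimes V)=0\quad(j<0).$$
This proves (i).

For (ii), let $\phi:\mathcal A\to\mathcal B$ be a map of Hilbert complexes, obtained from free models, that represents $R\Gamma_c(U,P\otimes V)\to R\Gamma(S,P\otimes V)$. We claim that, for $j<0$,
$$\operatorname{dist}(a,d\mathcal A^{j-1})\le C\|da\|\quad\text{for all } a\in\mathcal A^j. \tag{3}$$
Otherwise there are unit vectors $a_k\perp d\mathcal A^{j-1}$ with $da_k\to0$. They define a nonzero cocycle, orthogonal to the coboundaries, with coefficients in the ultrapower of $V$. This contradicts Artin vanishing for that ultrapower.

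The cone of $\phi$ is a model for the cohomology of $S\cap H$. Represent $x$ by $b\in\mathcal B^j$. The hypothesis gives $b_k\in\mathcal B^{j-1}$ and $a_k\in\mathcal A^j$ with $db_k+\phi a_k\to b$ and $da_k\to0$. By (3), there are $a'_k$ with $a_k-da_k'\to0$. Then $d(b_k+\phi a'_k)\to b$. ∎

### Restriction to a hyperplane

**Lemma 11.** *Let $f:Y\to S$ be a morphism from a projective manifold. Let $H$ be a hyperplane transverse to $f$, and put $Y_H=f^{-1}H$. Then the restriction $\bar H^k(Y,E)\to\bar H^k(Y_H,E)$ is zero for every $k$.*

*Proof.* We may assume that $Y$ is connected of dimension $n$ and that $f$ is nonconstant. Fix $v\in\bar H^k(Y)$ and a Kähler form $\omega$ on $Y$. For $t>0$ put $\omega_t=\omega+tf^*\kappa$. By Lemma 7 and (H4), the norms $\|v\|_{\omega_t}$ and $\|v|_{Y_{H'}}\|_{\omega_t}$ are independent of $t$, for every transverse hyperplane $H'$.

Suppose that $v|_{Y_H}\ne0$. For $H'$ in a small neighbourhood $\mathcal U$ of $H$, the manifold $Y_{H'}$ is isotopic to $Y_H$. The isotopy identifies the restrictions of $v$, and the metrics induced by $\omega$ are uniformly equivalent. So $\|v|_{Y_{H'}}\|^2_\omega\ge\eta>0$ on $\mathcal U$.

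Let $v_t$ be the $\omega_t$-harmonic representative of $v$. We have $\omega_t\ge tf^*\omega_{FS}$. Crofton's formula expresses $f^*\omega_{FS}$ as the average of the currents $[Y_{H'}]$. Restriction to a submanifold does not increase pointwise norms. Hence
$$n!\,\|v\|^2_\omega=\int_Y|v_t|^2_{\omega_t}\,\omega_t^n\ \ge\ t\int_{\mathcal U}\Big(\int_{Y_{H'}}|v_t|^2_{\omega_t}\,\omega_t^{n-1}\Big)dH'\ \ge\ t\,(n-1)!\,\eta\operatorname{vol}(\mathcal U).$$
This is impossible for large $t$. ∎

### Proof of Theorem 3

*Vanishing.* Take a hyperplane $H$ transverse to $f$, and let $x\in\mathbb H^j(S,P\otimes E)$ with $j\ne0$. Up to shift, $P$ is a summand of $Rf_*\mathbb C_Y$. So $x$ defines a class $y\in H^*(Y,E)$ that projects back to $x$.

If $j<0$, then $y|_{Y_H}$ is negligible by Lemma 11. By proper base change, $x|_{S\cap H}$ is negligible. By Lemma 10(ii), so is $x$.

If $j>0$, then $y$ vanishes on $Y\setminus Y_H$ by Lemma 10(i). So $y$ is the Gysin image of a class $z$ on $Y_H$. For every $w$, Lemma 11 gives $(y,w)_Y=(z,w|_{Y_H})_{Y_H}=0$. By (H2), $y$ vanishes in $\bar H^*(Y)$. Hence $y$ and $x$ are negligible.

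Thus the Hilbert complex computing $\mathbb H^*(S,P\otimes E)$ has no nonzero harmonic vector in any degree $j\ne0$. This complex is the ultrapower of $M(P)\otimes\ell^2\Gamma$. The Laplacian of the latter is therefore invertible in every degree $j\ne0$, since a sequence of almost harmonic unit vectors would give a harmonic unit vector in the ultrapower.

It follows that $\mathbb H^j_{(2)}(\tilde S,P)=0$ for $j\neq0$, and that all differentials have closed range. So $\mathbb H^0_{(2)}(\tilde S,P)$ is a Hilbert $\Gamma$-module. Taking the alternating sum of the ranks of $M(P)$ gives
$$\dim_\Gamma\mathbb H^0_{(2)}(\tilde S,P)=\chi(S,P). \tag{4}$$

*Intersection cohomology.* Let $n=\dim S$. The case $n=0$ is trivial, so assume $n\ge1$. Take a projective resolution $f:Y\to S$ that is an isomorphism over $S_{\rm reg}$ and for which $D=f^{-1}(S_{\rm sing})$ is a simple normal crossing divisor. The decomposition theorem [BBD, dCM] gives
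$$Rf_*\mathbb C_Y[n]\simeq IC_S\oplus K,$$
with $K$ supported on $S_{\rm sing}$. Hence $IH^k_{(2)}(\tilde S)=\mathbb H^{k-n}_{(2)}(\tilde S,IC_S)$ vanishes for $k\ne n$.

The class of $f^*\kappa$ is big and hyperbolic. Theorem 1(b) provides a nonzero holomorphic $n$-form $\eta$ on $Y$ with values in $E_0$. It is closed, and $(\eta,\eta)_Y\ne0$.

The form $\eta$ restricts to zero on each component of $D$. So it defines a class in $H^n(Y,D;E_0)=H^n_c(Y\setminus D,E_0)$. The pairing of this class with $[\eta]|_{Y\setminus D}$ is $(\eta,\eta)_Y$, so $[\eta]|_{Y\setminus D}\ne0$. Classes coming from $K$ vanish on $Y\setminus D$. Therefore $[\eta]$ has a nonzero component in $IH^n_{(2)}(\tilde S)$. ∎

### Proof of Corollary 4

Put $\delta=\delta(f)$. The decomposition theorem [BBD, dCM] gives
$$Rf_*\mathbb C_X[m]\simeq\bigoplus_{|i|\le\delta}P_i[-i],\qquad P_i={}^p\mathcal H^i(Rf_*\mathbb C_X[m]),$$
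where each $P_i$ is a direct sum of intersection complexes $IC_T(L)$. Theorem 3 with $S=N$, together with (4), gives $b^{(2)}_{m+i}(\tilde X)=\chi(N,P_i)$.

Choose $Z$ attaining the maximum in the definition of $\delta$. Put $S=f(Z)$, $\nu=\dim S$ and $e=\dim Z-\nu$, so that $2e-m=\delta-\nu$. By maximality, the fibre of $f$ over a general point of $S$ has dimension exactly $e$.

On a dense open subset of $S$, the sheaf $R^{2e}f_*\mathbb C$ is therefore the permutation local system on the $e$-dimensional components of the fibres. In particular, it has the constant sheaf as a direct summand. On the other hand,
$$R^{2e}f_*\mathbb C=\bigoplus_{i\le\delta}\mathcal H^{\delta-i-\nu}(P_i).$$
At a general point of $S$, the stalk of $IC_T(L)$ lies in degrees less than $-\nu$ if $T\supsetneq S$. It lies in degree $-\nu$ if $T=S$, and is zero otherwise. So only the summands of $P_\delta$ with support $S$ contribute.

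Hence $IC_S$ is a summand of $P_\delta$, and Theorem 3 gives $b^{(2)}_{m+\delta}>0$. Poincaré duality gives $b^{(2)}_{m-\delta}>0$. ∎

## 6. Proof of Theorem 5

We use a quantitative form of Ahlfors' length–area method, which also underlies Theorem C of [BDET].

Take $\varphi$ and $\omega$ as in (B1), and put $K=\|\theta\|_\infty>0$. Let $f:\mathbb D\to X$ be holomorphic with $x=f(0)\notin B$. For $t<0$, let $A(t)$ be the area of $f$ on $\{|z|<e^t\}$, and let $\ell(t)$ be its length on $\{|z|=e^t\}$. Put $T(t)=\int_{-\infty}^tA$. The constants $C_i$ below are independent of $f$ and $x$.

Cauchy–Schwarz gives $\ell^2\le2\pi A'$. Lift $f$ to $\tilde X$ and integrate the inequality $\omega\le d\theta+i\partial\bar\partial\varphi$. Stokes' formula, Jensen's formula and $\varphi\le0$ give
$$T(t)\le K\int_{-\infty}^t\ell+\pi|\varphi(x)|. \tag{5}$$

The mean value inequality for holomorphic curves [MS, Lemma 4.3.1] gives $\varepsilon_0>0$ and $C_0$ such that
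$$A(t)\le\varepsilon_0\ \Longrightarrow\ |f'|\le C_0e^{-t}\ \text{ on }\{|z|\le e^{t-1}\}. \tag{6}$$
If $A(-2)\le\varepsilon_0$, this bounds $|f'(0)|$. Otherwise choose $t_0<-2$ with $A(t_0)=\varepsilon_0$.

Using (6) on $(-\infty,t_0-1]$ and Cauchy–Schwarz on $[t_0-1,t_0]$, we get $\int_{-\infty}^{t_0}\ell\le C_1$. For $t\ge t_0$ we have $K\ell\le A/2+\pi K^2A'/A$. Substituting in (5) and using $A=T'$ yields
$$T\le M+b\log T'\quad\text{on }[t_0,0),\qquad M=C_2+2\pi|\varphi(x)|,\quad b=2\pi K^2 .$$

Thus $T'e^{-(T-M)/b}\ge1$. Integrating over $(-1,0)$ gives $be^{-(T(-1)-M)/b}\ge1$, that is, $T(-1)\le M+b\log b$. Since $A$ is increasing, we also have $T(-1)\ge\varepsilon_0(-1-t_0)$. Hence
$$-t_0\le C_3+\frac{2\pi}{\varepsilon_0}|\varphi(x)|.$$
By (6), in both cases,
$$|f'(0)|\le C_4\,e^{2\pi|\varphi(x)|/\varepsilon_0}.$$

The function $\varphi$ has analytic singularities along $B$. Łojasiewicz's inequality therefore bounds $e^{\varphi}$ below by a constant times a power of $\operatorname{dist}(\cdot,B)$. This proves the estimate for $F_X$.

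The Kobayashi pseudodistance is the integrated form of $F_X$ [Roy]. So it separates each $x\notin B$ from every other point of $X$. If $X$ is weakly Kähler hyperbolic, $\alpha$ can be chosen with $B=Z_X$ [BDET, Remark 2.25]. ∎
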